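\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{re}[thry]{Remark}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{lm}[thry]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\Alg}{\mathfrak A}
\newcommand{\Met}{{\cal M}et}
\newcommand{\Sing}{{\cal M}_{\rm sing}}
\newcommand{\End}{{\rm End}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\grad}{{\rm grad}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\bigskip}

\begin{document}

\title{Iterated Green operators, injective points of instantons, and the Morse--Smale property of the Chern--Simons flow for generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We begin by studying how the obstructions to deforming an instanton on a cylinder $\R\times Y$ react to time-independent variations of the metric. The higher variations are governed by iterates of a Green operator. From the poles of these iterates we recover enough information to localize an obstruction at a single instant.

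We then prove a generic metrics theorem for cylinders. Let $Y$ be a closed oriented 3-manifold with an $SU(2)$- or $SO(3)$-bundle whose flat connections are non-degenerate in the sense of Bott. For a generic metric {\it on $Y$}, every non-constant finite energy trajectory of the {\it unperturbed} Chern--Simons flow is regular. In particular, the Floer complex of a homology sphere with non-degenerate flat connections can be defined without holonomy perturbations. The regularity theorem also holds in families, and for trajectories with full holonomy in any compact simple group.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This article is concerned with the transversality problem in instanton Floer theory. Let $Y$ be a closed, connected, oriented 3-manifold and $P$ an $SU(2)$- or $SO(3)$-bundle over $Y$. A metric $g$ on $Y$ defines the gradient flow
$$\dot A=-*_gF_A$$
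of the Chern--Simons functional. Its stationary points are the flat connections, which do not depend on $g$. Its trajectories are the instantons on the cylinder $Z=\R\times Y$ with the metric $dt^2+g$. Floer's construction \cite{F} requires the moduli spaces of trajectories to be regular; in other words, the flow should be Morse--Smale.

On a closed 4-manifold one obtains regularity by choosing a generic metric \cite{FU}, \cite{DK}. The same works on manifolds with cylindrical ends if the metric may be varied freely on a compact piece \cite{MMR}. On $Z$ such variations destroy the translation invariance, and with it the flow. The standard treatments therefore add functions of holonomy to the functional, even when the flat connections are non-degenerate (see \cite{F}, \cite{D}, and \cite{CDX} for higher rank). The resulting equations are non-local and their solutions are no longer instantons. This leaves the question whether the metric of $Y$ alone is sufficient. To our knowledge it has remained open, already for $SU(2)$. We answer it as follows (Theorem \ref{smale}):
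\begin{quote}
{\it If the Chern--Simons functional is Morse or Morse--Bott, then for a residual set of smooth metrics on $Y$ all non-constant finite energy trajectories of its gradient flow are regular.}
\end{quote}

Let us explain the difficulty. An obstruction at a trajectory $A$ is a time-dependent $\ad P$-valued 1-form $\eta$ on $Y$. Put $B=*_gF_{A(t)}$. The obstruction survives all first order variations of $g$ precisely when
\begin{equation}\label{first}
\int_\R\langle\eta(v),B(v)\rangle\,dt=0\qquad\hbox{for all } v\in TY\ .
\end{equation}
The argument of Freed and Uhlenbeck starts from a {\it pointwise} orthogonality relation and deduces that one of the two forms has small rank. The averaged relation (\ref{first}) gives no such information.

Our starting point is an idea of Teleman \cite{Te}, which underlies his generic regularity theorem at the reductions. In constructing his admissible metrics he has to move an anti-selfdual harmonic form $\omega$ at one of its zeros, where a variation $m$ of the metric has no pointwise effect. He uses instead the effect at a distance
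\begin{equation}\label{green}
\omega\longmapsto d^-G^+(m\,\omega)\ ,
\end{equation}
where $G^+$ is a right inverse of $d^+$, and obtains transversality from the singularity of the kernel of this operator. We couple (\ref{green}) to the instanton and {\it iterate} it. The singularities of the iterates contain covariant derivatives in arbitrary order, hence also their commutators, and these can take over the role of the holonomy perturbations.

The proof has three steps, which occupy the first three sections.
\medskip

\noindent 1. We show that, at a dense set of points $(t,y)$, the curvature and its derivatives distinguish $t$ from all other instants. At such a point an integral over $\R\times\{y\}$ can be localized by inserting polynomials in these quantities.
\medskip

\noindent 2. We evaluate the $n$-th derivative of the obstruction map on $n$ rapidly oscillating variations of $g$. The terms of the resulting expansion are rational in the phases. If they all vanished, their leading poles at complex null phases would show that (\ref{first}) persists after the insertions of step 1, and this forces $\eta=0$.
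\medskip

\noindent 3. Using many disjoint balls in $Y$, we deduce that the singular locus of the parameterized moduli space has infinite codimension. This gives regularity for generic metrics and for generic families of metrics (Theorem \ref{generic}).
\medskip

Section \ref{appl} contains the applications to Floer theory, and three auxiliary lemmas are proved in the Appendix. Two limitations should be mentioned. When the flat connections are not Morse--Bott, only exponentially converging trajectories are covered. For groups of higher rank we treat only trajectories with full holonomy.

Several ingredients have precedents elsewhere. Injective points are modeled on the regular points of Floer, Hofer and Salamon \cite{FHS}. Henry \cite{H} used rapidly oscillating variations to show that a failure of transversality has infinite codimension. Related infinite codimension results, for Petri's condition, are found in \cite{W}, \cite{DW}, \cite{MS}. Complex null phases are a classical tool in inverse problems \cite{SU}, and in \cite{CLOP} parallel transport along broken light rays is extracted from the higher linearizations of a wave equation. The algebraic remark used in step 3 is the standard lower bound for the strength of a polynomial \cite{AH}.

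\section{Injective points of instantons on a cylinder}

\subsection{The curvature algebra}

From now on $G$ is a compact connected Lie group with simple Lie algebra $\g$, $P$ is a $G$-bundle over $Y$, and $E=\ad P$ carries an invariant inner product. We use the same symbols for the pull-backs to $Z$. Writing a 2-form on $Z$ as $\Omega=dt\wedge\Omega'+\Omega''$, where $\Omega'$, $\Omega''$ are time-dependent forms on $Y$, we put
$$b(\Omega):=*_g\Omega''\ ,\qquad p(\Omega):=\Omega'+b(\Omega)\ .$$
A connection $A$ on $Z$ is an instanton when $p(F_A)=0$. We write $B:=b(F_A)$. The Sobolev space with weight $(\cosh t)^\delta$ is denoted by $L^2_{k,\delta}$. Fix $\delta>0$. A smooth section will be called {\it decaying} if all its covariant derivatives belong to $L^2_{0,\delta}$.

In this section $g$ is smooth and $A$ is a smooth instanton with decaying curvature.

\begin{dt} A connection is called full if its holonomies around contractible loops act irreducibly on $\g$.
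\end{dt}
This condition is open in the ${\cal C}^0$-topology. It means that the holonomy algebra is $\g$, because the holonomy algebra is an invariant subspace.

\begin{re}\label{su2} If $\g=su(2)$ and $A$ is not flat, then $A$ is full.
\end{re}
\pf Otherwise the holonomy algebra defines a flat real line subbundle of $E$ in which $F_A$ takes its values. The Bianchi identity reads $\partial_tB=-*dB$. The component of $B$ along an eigenform of $*d$ is then an exponential function of $t$, and it is square integrable only if it vanishes. Hence $B=0$. \qed

Let $U\subset Y$ be a coordinate ball, $\nabla_1,\nabla_2,\nabla_3$ the covariant derivatives on $E$ in the coordinate directions, and $R=\ad(F_A)$ the curvature of $E$. The {\it curvature algebra} $\Alg$ is the algebra of sections of $\End(E)$ over $\R\times U$ generated by ${\cal C}^\infty(U)$ and the sections
$$\nabla_{i_1}\cdots\nabla_{i_k}R_{ij}\ ,\qquad k\geq0\ ,$$
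all indices being spatial. The scalar coefficients do not depend on $t$.

\begin{lm}\label{alg} The elements of $\Alg$, regarded as operators on sections of $E$, belong to the algebra generated by ${\cal C}^\infty(U)$ and $\nabla_1,\nabla_2,\nabla_3$. Moreover $\Alg$ contains all components of $R$, and it is stable under transposition, under the $\nabla_i$, and under $\nabla_t$.
\end{lm}
\pf The first statement follows from $R_{ij}=[\nabla_i,\nabla_j]$ and $\nabla_iu=[\nabla_i,u]$. The sections $\nabla_{i_1}\cdots\nabla_{i_k}R_{ij}$ are skew-symmetric. By the instanton equation $R_{ti}$ is a combination of the $R_{jk}$ with coefficients in ${\cal C}^\infty(U)$. Stability under $\nabla_t$ follows by induction from $\nabla_tR_{ij}=\nabla_iR_{tj}-\nabla_jR_{ti}$ and $\nabla_t\nabla_iu=\nabla_i\nabla_tu+[R_{ti},u]$. \qed

Let $\rho_z:\Alg\to\End(E_z)$ be the evaluation at $z$. We say that $(t,y)$ and $(t',y)$ are {\it partners} if $t\neq t'$ and $\tr\,u(t,y)=\tr\,u(t',y)$ for all $u\in\Alg$.

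\begin{dt} A point $z\in\R\times U$ is called injective if $\rho_z$ is onto and $z$ has no partner.
\end{dt}

\begin{pr}\label{dense} If $A$ is full, the injective points are dense in $\R\times U$.
\end{pr}
\pf 1. The rank of $\rho_z$ is lower semicontinuous, hence locally constant on a dense open set. Over this set the algebras $\rho_z(\Alg)$ form a parallel subbundle of $\End(E)$, by Lemma \ref{alg}. Their commutants form a parallel subbundle too, and this one is flat, since its elements commute with $R$. By Lemma \ref{uc} in the Appendix, every element of a commutant extends to a parallel endomorphism over the universal cover of $Z$. It therefore commutes with $\ad(\g)$ and is a scalar. As $\rho_z(\Alg)$ is stable under transposition, the double commutant theorem shows that $\rho_z$ is onto on our dense open set.
\medskip

2. Suppose that $\rho_z$ is onto and $z$ has a partner for all $z$ in a non-empty open set $O$. We claim that, after shrinking $O$, there is a {\it constant} $T\ne0$ such that $(t+T,y)$ is a partner of $(t,y)$ for all $(t,y)\in O$.

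The space ${\cal I}=\{\tr\,u\mid u\in\Alg\}$ is stable under $\partial_t$ and the $\partial_i$. If $\partial_tI=0$ on $O$ for all $I\in{\cal I}$, any small $T\neq0$ will do. Otherwise we may assume that $\partial_tI$ has no zero in $O$, for some $I\in{\cal I}$. Then $\partial_tI\neq0$ at the partners as well. Write $\{\partial_tI\neq0\}$ as a countable union of compact boxes $J_\nu\times U_\nu$. The points $(t,y)\in O$ having a partner $(t',y)\in J_\nu\times U_\nu$ with $|t'-t|\geq1/l$ form a closed subset of $O$. By Baire's theorem one of these subsets has non-empty interior. On this interior $t'=\vartheta(t,y)$ is the unique solution in $J_\nu$ of
$$I(\vartheta(t,y),y)=I(t,y)\ ,$$
so $\vartheta$ is smooth. Differentiate this identity, and use that $\partial_tI$ and $\partial_iI$ take equal values at partners. The result is $\partial_t\vartheta=1$, $\partial_i\vartheta=0$, which proves the claim.
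\medskip

3. Applying the equality of traces to $u^Tu$, we see that
$$u(t,y)\longmapsto u(t+T,y)\ ,\qquad u\in\Alg\ ,$$
is a well defined isometry over $O$ from $\End(E)$ to its translate by $T$. It is smooth, and it is parallel by Lemma \ref{alg}. By Lemma \ref{uc} it extends to a parallel isometry over the universal cover. The two bundles have then curvatures of the same norm, so $|F_A|$ is $T$-periodic. A periodic decaying curvature vanishes, whereas $A$ is full. \qed

In particular $B\neq0$ on a dense open set, because $\rho_z(\Alg)=\R$ at interior points of the zero set of $B$.

\subsection{Localization in time}

\begin{pr}\label{local} Let $(t_0,y)$ be an injective point, and let $\Psi$ be a continuous integrable section of $\End(E)$ over $\R\times\{y\}$ such that
\begin{equation}\label{moments}
\int_\R\tr(u\Psi)\,dt=0\qquad\hbox{for all }u\in\Alg\ .
\end{equation}
Then $\Psi(t_0)=0$.
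\end{pr}
\pf Trivialize $E$ isometrically along the line and omit $y$ from the notation. Every $u\in\Alg$ tends to a scalar as $t\to\pm\infty$, so it defines a continuous function on $[-\infty,\infty]$. The identity (\ref{moments}) extends to the uniform closure $\overline\Alg$ of this algebra of functions.

Put $\mathfrak k=\ker\rho_{t_0}$. For $t\in[-\infty,\infty]\setminus\{t_0\}$, the common kernel of the operators $u(t)$, $u\in\mathfrak k$, is a module over the matrix algebra $\Alg/\mathfrak k=\End(E_{t_0})$. If it were non-zero, it would be the whole fibre for dimension reasons, and the representations $\rho_t$, $\rho_{t_0}$ would be isomorphic. For finite $t$ this is excluded because $t_0$ has no partner. For $t=\pm\infty$ it is excluded because $\rho_t$ acts by scalars. Thus some finite sum $\sum u_i^Tu_i$ with $u_i\in\mathfrak k$ is positive definite at $t$. A convergent series of such sums gives an element $w\in\overline\Alg$ which vanishes at $t_0$ and is positive definite at every other point of $[-\infty,\infty]$.

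The elements $w_l=\max(1-lw,0)\in\overline\Alg$ are positive semidefinite, satisfy $w_l(t_0)=1$, and their supports shrink to $t_0$. Along a subsequence, $\int w_l\,dt\big/\int\tr\,w_l\,dt$ converges to an endomorphism $w_\infty$ of trace 1. Applying (\ref{moments}) to $u'w_lu''$ and passing to the limit, we get
$$\tr\big(u'(t_0)\,w_\infty\,u''(t_0)\,\Psi(t_0)\big)=0\qquad\hbox{for all }u',u''\in\Alg\ .$$
The products $u'(t_0)w_\infty u''(t_0)$ span $\End(E_{t_0})$, so $\Psi(t_0)=0$. \qed

\section{The parameterized moduli space around an obstructed instanton}

\subsection{Local models}\label{models}

In dimension three a metric is determined by its Hodge operator $*_g:\Lambda^2_Y\to\Lambda^1_Y$, which is the tensor density $g/{\rm vol}_g$. In this way we regard the space $\Met^4$ of ${\cal C}^4$-metrics as an open convex cone in a separable Banach space. The smooth metrics form a dense subset $\Met$, which we endow with the ${\cal C}^\infty$-topology. The metrics near $g$ have Hodge operators $(1+m)*_g$, where $m$ is a small $g$-symmetric endomorphism of $\Lambda^1_Y$. Their instanton equation is
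\begin{equation}\label{asd}
p(F_A)+m\,b(F_A)=0\ .
\end{equation}

We allow the limits of our instantons to move. Let $C$ be a finite dimensional real analytic manifold, possibly a point. Let $\alpha_\pm(c)$, $c\in C$, be smooth flat connections on $P$ which depend analytically on $c$ in the ${\cal C}^4$-norm. They may be reducible or degenerate. Interpolating with a fixed cut-off function of $t$, we obtain connections $A_c$ on $Z$ which agree with $\alpha_\pm(c)$ for $\pm t\geq1$. Put
$${\cal A}=\{(c,A)\mid A-A_c\in L^2_{3,\delta}\}\ ,\qquad{\cal B}={\cal A}/{\cal G}\ ,$$
where ${\cal G}$ consists of the gauge transformations which differ from the identity by an element of $L^2_{4,\delta}$.

We call $(g,c)$ {\it admissible} if neither $\delta$ nor $-\delta$ is an eigenvalue of the operators
$$(\xi,a)\longmapsto(-d_\alpha^*a\,,\ *d_\alpha a-d_\alpha\xi)\ ,\qquad\alpha=\alpha_\pm(c)\ ,$$
on $(\Lambda^0_Y\oplus\Lambda^1_Y)\otimes E$. This is an open condition. The parameterized moduli space is
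$${\cal M}=\{(g,[c,A])\in\Met^4\times{\cal B}\mid(g,c)\hbox{ is admissible, }A\hbox{ is a full $g$-instanton}\}\ .$$

\begin{dt} A point of ${\cal M}$ is called regular if the linearization of (\ref{asd}) with respect to $(c,A)$ maps onto $L^2_{2,\delta}$. The singular locus $\Sing$ consists of the points at which even the linearization with respect to $(m,c,A)$ is not onto.
\end{dt}

Fix a point $(g,[c_0,A])\in{\cal M}$ with $g$ smooth, and put $D=p\circ d_A$. We use the following standard facts (\cite{LM}, \cite[Chapters 3, 4]{D}, \cite{MMR}). The representative $A$ can be chosen smooth, and its curvature is decaying. The operators
$$(d_A^*,D):L^2_{3,\delta}\to L^2_{2,\delta}\ ,\qquad d_A^*d_A:L^2_{4,\delta}\to L^2_{2,\delta}$$
are Fredholm, and the second one is injective. The space ${\cal B}$ is a separable Banach manifold, with charts given by slices. If $W$ is a finite dimensional complement of the range of $d_A^*d_A$, the condition $d_A^*a\in W$ defines a closed complement of the range of $d_A$, hence a slice.

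Choose coordinates on $C$ centered at $c_0$. Near our point, ${\cal M}$ is the zero set of the analytic map
$$\Phi(m,x)=\big(d_A^*a-w\,,\ p(F)+m\,b(F)\big)\ ,\qquad x=(c,w,a)\in{\cal X}:=\R^{\dim C}\oplus W\oplus L^2_{3,\delta}\ ,$$
where $F$ is the curvature of $A+(A_c-A_{c_0})+a$. The operator $L=\partial_x\Phi(0,0)$ is Fredholm. Let $\pi$ be a projection onto its range. Choose a complement ${\cal X}'$ of $\ker L$ which is the common kernel of finitely many functionals $\ell_i$, each acting on $a$ by pairing with a smooth compactly supported form. By the analytic implicit function theorem, the solutions of $\pi\Phi=0$ near the origin form a manifold
$${\cal K}=\{(m,\,s+x(m,s))\mid(m,s)\in{\cal U}\times V\}\ ,\qquad V\subset\ker L\ ,\quad x(m,s)\in{\cal X}'\ .$$
We identify ${\cal K}$ with ${\cal U}\times V$, and call it a {\it local model}. It is a submanifold of $\Met^4\times{\cal B}$, in which ${\cal M}$ is cut out by the analytic map $\kappa=(1-\pi)\Phi$, with finite dimensional target. A zero of $\kappa$ is regular when $\partial_s\kappa$ is onto, and it belongs to $\Sing$ when $d\kappa$ is not onto.

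Since $Dd_A=0$, the range of $L$ contains all pairs with vanishing second component. A functional which annihilates this range is therefore given by a section $\eta$ of $\Lambda^1_Y\otimes E$ over $Z$ with $D^*\eta=0$. By elliptic estimates on the bands $[t,t+1]\times Y$, this section is smooth and all its derivatives lie in $L^2_{0,-\delta}$. Hence, for decaying $f$, the integral $\int_\R\langle\eta,f\rangle dt$ converges absolutely and is a smooth function on $Y$.

For the rest of this section we fix such an obstruction $\eta\neq0$. We will study the multilinear forms
$$\Theta_n:=\partial_m^n\,\eta(\kappa)\,(0,0)\ ,\qquad n\geq2\ .$$
All multilinear maps, including the inner products, are extended $\C$-multilinearly.

\subsection{Oscillating variations of the metric}

Put $[n]=\{1,\dots,n\}$. For real functions $\varphi_1,\dots,\varphi_n$ on a ball $U\subset Y$ and $S\subset[n]$, write
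$$\varphi_S=\sum_{j\in S}\varphi_j\ ,\qquad\zeta_S=d\varphi_S\ ,\qquad q_S=\zeta_S\cdot\zeta_S\ .$$
We say that the $\varphi_j$ form a {\it phase system} if $\varphi_{[n]}=0$ and $q_S$ vanishes nowhere for $\emptyset\neq S\neq[n]$. Let $\mu_j$ be smooth complex symmetric endomorphisms of $\Lambda^1_Y$ with compact support in $U$. We consider the variations
$$m_j=e^{\varphi_j/h}\mu_j\ ,\qquad h=\frac1{i\lambda}\ ,\quad\lambda\to+\infty\ .$$

In terms of the operators on the slices $\{t\}\times Y$, one has
$$D(\xi\,dt+a)=\nabla_ta+*d_Aa-d_A\xi\ ,\qquad D^*u=-(d_A^*u)\,dt-\nabla_tu+*d_Au\ .$$
Thus $\Box:=DD^*$ differs from the rough Laplacian $\nabla^*\nabla$ of $Z$ by a term of order zero. Denote conjugation by a subscript: $\Box_S=e^{-\varphi_S/h}\,\Box\,e^{\varphi_S/h}$, and similarly for the other operators. Then
\begin{equation}\label{conj}
\begin{gathered}
h(d_A)_S=\zeta_S\wedge\cdot+h\,d_A\ ,\qquad hD^*_Su=(\zeta_S\cdot u)\,dt+\zeta_S\times u+hD^*u\ ,\\
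-h^2\Box_S=q_S+hX_S-h^2\Box\ ,\qquad X_S:=2\nabla_{\grad\,\varphi_S}+{\rm div}\,\grad\,\varphi_S\ .
\end{gathered}
\end{equation}
Note that $X_S$ involves only spatial derivatives.

We define formal power series in $h$ by induction on $S$. Start with $\Omega_\emptyset=F_A$, and for $S\neq\emptyset$ put
\begin{equation}\label{rec1}
Q_S=\frac12\sum_{\emptyset\neq T\subsetneq S}[a_T\wedge a_{S\setminus T}]\ ,\qquad f_S=p(Q_S)+\sum_{j\in S}\mu_j\,b(\Omega_{S\setminus\{j\}})\ .
\end{equation}
If moreover $S\neq[n]$, put
\begin{equation}\label{rec2}
u_S=(q_S+hX_S-h^2\Box)^{-1}f_S\ ,\qquad a_S=h^2D_S^*u_S\ ,\qquad\Omega_S=(d_A)_Sa_S+Q_S\ .
\end{equation}
The coefficients of these series are decaying sections. They are given by differential operators which are multilinear in the $\mu_j$, $j\in S$. By construction $D_Sa_S=-f_S$ and $(d_A^*)_Sa_S=0$. The passage from $\Omega_{S\setminus\{j\}}$ to $\Omega_S$ is the formal version of Teleman's operator (\ref{green}). From (\ref{conj}) we obtain
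\begin{equation}\label{symbol}
a_S=O(h)\,u_S\ ,\qquad b(\Omega_S)=\big(\zeta_S\zeta_S^T-q_S+O(h)\big)u_S+b(Q_S)\ ,
\end{equation}
where $O(h)$ stands for $h$ times a differential operator which is polynomial in $h$ and in the derivatives of the phases.

\begin{lm}\label{wkb} As $\lambda\to\infty$ one has the asymptotic expansion
$$\Theta_n(m_1,\dots,m_n)\sim\int_Z\langle\eta,f_{[n]}\rangle\ .$$
\end{lm}
\pf Let $x_S$ be the mixed derivative of $m\mapsto x(m,0)$ at $0$ in the directions $m_j$, $j\in S$. The corresponding derivative of $\Phi(m,x(m,0))$ is $Lx_S+r_S$, where $r_S$ is a sum of fixed bounded multilinear expressions in the $m_j$ and the $x_T$ with $T\subsetneq S$. Thus $Lx_S=-\pi r_S$. The norms of all these vectors grow at most polynomially in $\lambda$.

We claim that $x_S\sim(0,0,e^{\varphi_S/h}a_S)$ in ${\cal X}$ for $\emptyset\neq S\neq[n]$. This means that the error is $O(\lambda^{-k})$, for any given $k$, if the series is truncated at a sufficiently high order. Assume the claim for the non-empty proper subsets of $S$. Expanding (\ref{asd}) gives
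\begin{equation}\label{source}
r_S\sim(0,e^{\varphi_S/h}f_S)\ .
\end{equation}
Let $\tilde x_S$ be a high order truncation of $(0,0,e^{\varphi_S/h}a_S)$. Then
$$L(x_S-\tilde x_S)=-\pi(r_S+L\tilde x_S)=O(\lambda^{-k})\ .$$
Moreover $\ell_i(x_S)=0$, and $\ell_i(\tilde x_S)=O(\lambda^{-\infty})$ because $d\varphi_S$ has no zeros. The operator $(L,(\ell_i))$ is bounded below, so the claim follows.

Consequently (\ref{source}) holds for $S=[n]$ as well. Since $\eta\circ L=0$ and $\varphi_{[n]}=0$, this proves the lemma. \qed

We need a pointwise form of this expansion. Replace $\mu_n$ by $\chi\mu_n$, where $\chi$ is a function on $U$. The coefficient of $h^d$ in $\int_\R\langle\eta,f_{[n]}\rangle dt$ becomes ${\cal L}_d\chi$, for a scalar differential operator ${\cal L}_d$ on $U$. Let $\Xi_d:={\cal L}_d^T1$, where ${\cal L}_d^T$ is the formal transpose. Then
\begin{equation}\label{xi}
\Theta_n(m_1,\dots,m_{n-1},\chi m_n)\sim\sum_{d\geq0}h^d\int_Y\chi\,\Xi_d\ .
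\end{equation}
For a fixed point $y$, the number $\Xi_d(y)$ is a polynomial in finitely many Taylor coefficients of the $\mu_j$ and $\varphi_j$ at $y$, and in the numbers $1/q_S(y)$.

\subsection{The poles of the iterated Green operator}

\begin{pr}\label{nonzero} There exist $n\geq2$, a phase system on a ball, endomorphisms $\mu_1,\dots,\mu_n$ and $d\geq0$ such that $\Xi_d$ does not vanish identically.
\end{pr}

We will not compute $\Xi_d$. The idea is to let the covectors $\zeta_{\{1,\dots,j\}}$ approach the complex null cone simultaneously. Only two chains of Green operators contribute to the pole of highest order, and they are transposes of each other.
\medskip

\pf By Proposition \ref{dense} there is an injective point $(t_0,y)$ at which both $\eta$ and $B$ are non-zero. Suppose that $\Xi_d(y)=0$ for all choices of the data near $y$.

The recursion (\ref{rec1}), (\ref{rec2}) makes sense for Taylor series along $\R\times\{y\}$, with complex formal power series at $y$ as phases and as entries of the $\mu_j$. One only needs $\varphi_{[n]}=0$ and $q_S(y)\neq0$ for $\emptyset\neq S\neq[n]$. A rational function which vanishes on a non-empty open set of real points is zero. Hence $\Xi_d(y)=0$ for these complex data too.
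\medskip

1. {\it The phases.} Fix a complex covector $\omega_0\neq0$ at $y$ with $\omega_0\cdot\omega_0=0$. Take coordinates centered at $y$ such that $\omega_0\cdot dy_3\neq0$. For $\omega$ near $\omega_0$ there is a unique formal series $\theta^\omega$ which is linear on $\{y_3=0\}$ and satisfies
$$d\theta^\omega(y)=\omega\ ,\qquad d\theta^\omega\cdot d\theta^\omega=\omega\cdot\omega\quad\hbox{(a constant)}\ .$$
Indeed, this is a non-characteristic formal Cauchy problem. The coefficients of $\theta^\omega$ are holomorphic in $\omega$. Let ${\cal N}$ be a small connected neighborhood of $\omega_0$ in the null cone.

Choose $\omega_1,\dots,\omega_{n-1}\in{\cal N}$ and $\tau_1,\dots,\tau_{n-1}\in\C^*$. Choose holomorphic curves $\omega_j(\epsilon)$ with $\omega_j(0)=\omega_j$ and $\omega_j(\epsilon)\cdot\omega_j(\epsilon)=\epsilon\tau_j$. Put
$$\theta_j=\theta^{\omega_j(\epsilon)}\ ,\qquad\theta_0=\theta_n=0\ ,\qquad\varphi_j=\theta_j-\theta_{j-1}\ .$$
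The sets $\{1,\dots,j\}$ and $\{j+1,\dots,n\}$, $0<j<n$, will be called {\it segments}. For these two sets $\varphi_S=\theta_j$ and $\varphi_S=-\theta_j$ respectively, so $q_S$ is the constant $\epsilon\tau_j$. For every other non-empty proper subset $S$, the phase $\varphi_S$ is a sum, with signs, of at least two different $\theta_j$. The null cone in $\C^3$ is irreducible, and the sum or difference of two general null vectors is not null. Hence, for a dense set of $(\omega_1,\dots,\omega_{n-1})\in{\cal N}^{n-1}$, one has $q_S(y)\neq0$ at $\epsilon=0$ for all these other subsets. We make such a choice.
\medskip

2. {\it The order of the poles.} Substitute $h=\epsilon\sigma$, where $\sigma$ is a new formal variable. We write $O(\epsilon^{-k})$ for a series in $\sigma$ all of whose coefficients have a pole of order at most $k$ at $\epsilon=0$. The inverse in (\ref{rec2}) is $O(1)$ if $S$ is not a segment. For a segment it equals
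\begin{equation}\label{resolvent}
\epsilon^{-1}\big(\tau_j+\sigma X_S-\epsilon\sigma^2\Box\big)^{-1}\ .
\end{equation}
It follows by induction from (\ref{rec1}), (\ref{rec2}), (\ref{symbol}) that
$$Q_S=O(\epsilon^{2-|S|})\ ,\quad f_S=O(\epsilon^{1-|S|})\ ,\quad a_S=O(\epsilon^{1-|S|})\ ,\quad\Omega_S=O(\epsilon^{-|S|})\ ,$$
and that $\Omega_S=O(\epsilon^{1-|S|})$ if $S$ is neither empty nor a segment.

Therefore the coefficient of $\epsilon^{1-|S|}$ in $f_S$ comes only from those terms $\mu_jb(\Omega_{S\setminus\{j\}})$ for which $S\setminus\{j\}$ is empty or a segment. For a segment $S$ there is one such term. For $S=[n]$ there are two, given by $j=n$ and $j=1$.

Let $\zeta_j$ and $X_j$ be the values at $\epsilon=0$ of $\zeta_S$ and $X_S$, for $S=\{1,\dots,j\}$. Put
$$H_j^\pm=\zeta_j\zeta_j^T(\tau_j\pm\sigma X_j)^{-1}\ .$$
By (\ref{symbol}) and (\ref{resolvent}),
\begin{equation}\label{chains}
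\lim_{\epsilon\to0}\epsilon^{n-1}f_{[n]}=\mu_nH^+_{n-1}\mu_{n-1}\cdots H_1^+\mu_1B+\mu_1H_1^-\mu_2\cdots H^-_{n-1}\mu_nB\ .
\end{equation}
The formal transpose of $X_j$ is $-X_j$. Since $\zeta_j$ is closed and $\zeta_j\cdot\zeta_j$ is constant, one has $\nabla_{\zeta_j^\sharp}\zeta_j=0$. Thus $X_j$ commutes with multiplication by $\zeta_j$ and with contraction by $\zeta_j$. It follows that $(H_j^+)^T=H_j^-$, so the two operators applied to $B$ in (\ref{chains}) are transposes of each other.

For a spatial differential operator ${\cal W}$ put
$$\beta({\cal W}):=\int_{\R\times\{y\}}\big(\langle\eta,{\cal W}B\rangle+\langle{\cal W}\eta,B\rangle\big)\,dt\ .$$
This is the value at $y$ of the transpose of the operator $\chi\mapsto\int_\R\langle\eta,\chi{\cal W}B+{\cal W}^T(\chi B)\rangle dt$, applied to $1$. Hence (\ref{chains}), with $\chi\mu_n$ in place of $\mu_n$, yields
$$0=\lim_{\epsilon\to0}\epsilon^{d+n-1}\,\Xi_d(y)=(-1)^d\sum_{k_1+\dots+k_{n-1}=d}\beta({\cal W}_k)\prod_j\tau_j^{-k_j-1}\ ,$$
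where
\begin{equation}\label{word}
{\cal W}_k=(\mu_n\zeta_{n-1})\,X_{n-1}^{k_{n-1}}\,(\zeta_{n-1}^T\mu_{n-1}\zeta_{n-2})\,X_{n-2}^{k_{n-2}}\cdots(\zeta_2^T\mu_2\zeta_1)\,X_1^{k_1}\,(\mu_1\zeta_1)^T\ .
\end{equation}
Here the $X_j$ act on sections of $E$. Since the $\tau_j$ are arbitrary, $\beta({\cal W}_k)=0$ for every $k$. By continuity this holds for {\it all} $(\omega_1,\dots,\omega_{n-1})\in{\cal N}^{n-1}$.
\medskip

3. {\it Conclusion.} As $\zeta_j(y)\neq0$, there is a formal covector field $e$ with $e\cdot\zeta_j=1$. Any formal covector field $v$ is then of the form $\mu\zeta_j$, with the symmetric endomorphism $\mu=ve^T+ev^T-(v\cdot\zeta_j)ee^T$. So the two covector fields at the ends of (\ref{word}) and the scalar factors between the $X_j$ can be prescribed arbitrarily. Furthermore ${\cal N}$ spans $\C^3$, so the operators $X_j$ and the functions generate $\nabla_1,\nabla_2,\nabla_3$. Since $n$ is arbitrary, we conclude that
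$$\beta(v\,{\cal V}\,v^T)=0$$
for every $v$ and every operator ${\cal V}$ in the algebra generated by the functions and $\nabla_1,\nabla_2,\nabla_3$.

By Lemma \ref{alg} this applies to all ${\cal V}\in\Alg$. Take $v$ real and identify it with a vector. Then (\ref{moments}) holds for
$$\Psi=\eta(v)\otimes B(v)+B(v)\otimes\eta(v)\ ,$$
and Proposition \ref{local} gives $\Psi(t_0)=0$. But $v$ can be chosen such that $\eta(v)$ and $B(v)$ are both non-zero at $(t_0,y)$, and then $\Psi(t_0)\neq0$. \qed

\section{Generic regularity}

\subsection{The codimension of the singular locus}

\begin{thry}\label{codim} Let ${\cal K}$ be a local model. For every $k\geq0$, the set $\Sing\cap{\cal K}$ is contained in a countable union of submanifolds of codimension $k$ of ${\cal K}$.
\end{thry}
\pf This set is the common zero locus of a family of analytic functions, namely the components of $\kappa$ and the maximal minors of $d\kappa$ on constant vector fields. By Lemma \ref{analytic} it suffices to show that it contains no non-empty submanifold $\Sigma$ of finite codimension.

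Suppose that $\Sigma$ exists. We first note that it contains a point with smooth metric. Indeed, a tangent space of $\Sigma$ has a finite dimensional complement consisting of vectors with smooth $m$-component. All nearby translates of this complement meet $\Sigma$, and we can take a translate through a point with smooth metric.

Pass to a local model centered at such a point of $\Sigma$. Near the center $\Sigma$ lies in the new model, because $\Sigma\subset{\cal M}$. It still has finite codimension, say $k$, because both manifolds project to $\Met^4$ by Fredholm maps. Let $\psi_1=\dots=\psi_k=0$ be local equations of $\Sigma$, with independent differentials.

The center belongs to $\Sing$, so there is an obstruction $\eta\neq0$ such that the differential of $\eta(\kappa)$ vanishes there. The function $\eta(\kappa)$ vanishes on $\Sigma$, hence
$$\eta(\kappa)=\sum_{i=1}^k\psi_i\psi_i'\ ,\qquad\psi_i(0)=\psi_i'(0)=0\ ,$$
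with smooth functions $\psi_i'$. By the Leibniz rule,
\begin{equation}\label{leibniz}
\Theta_n(m_1,\dots,m_n)=\sum_{i=1}^k\ \sum_{\emptyset\neq S\subsetneq[n]}\partial_m^{|S|}\psi_i\big((m_j)_{j\in S}\big)\cdot\partial_m^{n-|S|}\psi_i'\big((m_j)_{j\notin S}\big)\ .
\end{equation}

Take $n$, the phases and the $\mu_j$ from Proposition \ref{nonzero}, and let $N>2^{n+1}k$. Choose $N$ disjoint balls in the open set $\{\Xi_d\neq0\}$. Cut off all the $m_j$ to the $l$-th ball. Then multiply $m_n$ by a function $\chi_l$ which is supported where the cut-off equals $1$, and satisfies $\int\chi_l\,\Xi_d\neq0$. Call the resulting variations $m_{jl}$. By (\ref{xi}), the number
$$e_l(\lambda):=\Theta_n(m_{1l},\dots,m_{nl})$$
has a non-trivial asymptotic expansion, so $1/e_l=O(\lambda^d)$. On the other hand $f_{[n]}$ depends locally on the $\mu_j$. Hence Lemma \ref{wkb} shows that $\Theta_n(m_{1l_1},\dots,m_{nl_n})=O(\lambda^{-\infty})$ unless $l_1=\dots=l_n$. Therefore the homogeneous polynomials
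$$P_\lambda(\xi):=\Theta_n\Big(\sum_l\frac{\xi_l}{e_l}\,m_{1l}\,,\ \sum_l\xi_lm_{2l}\,,\dots,\ \sum_l\xi_lm_{nl}\Big)\ ,\qquad\xi\in\C^N\ ,$$
converge to $\xi_1^n+\dots+\xi_N^n$ as $\lambda\to\infty$.

By (\ref{leibniz}), $P_\lambda$ is a sum of at most $2^nk$ products of two homogeneous polynomials of positive degree. There are fewer than $N$ factors in all, so they have a common zero on the unit sphere of $\C^N$. At this zero $dP_\lambda=0$. By compactness $\xi_1^n+\dots+\xi_N^n$ has a critical point on the unit sphere, which is absurd. \qed

\subsection{Generic metrics and generic families}\label{families}

Let $K$ be a compact manifold, possibly with boundary. Denote by $\Gamma$ the Baire space of smooth maps $\gamma:K\to\Met$ with given values on $\partial K$. A point of ${\cal M}$ with metric $\gamma(o)$, $o\in K$, is called {\it $\gamma$-regular} if the linearization of the instanton equation with respect to $(o,c,A)$ is onto.

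\begin{thry}\label{generic} Fix $G$, $P$, the flat connections $\alpha_\pm(c)$, $c\in C$, and the weight $\delta>0$.
\begin{enumerate}
\item For $g$ in a residual subset of $\Met$, all points of ${\cal M}$ with metric $g$ are regular.
\item For $\gamma$ in a residual subset of $\Gamma$, all points of ${\cal M}$ lying over the interior of $K$ are $\gamma$-regular.
\end{enumerate}
\end{thry}
\pf The first statement is the case in which $K$ is a point. By separability, countably many local models cover the points of ${\cal M}$ with smooth metric. So it suffices to consider one model ${\cal K}={\cal U}\times V$.

The set $\kappa^{-1}(0)\setminus\Sing$ is a submanifold of finite codimension of ${\cal K}$. By Theorem \ref{codim}, $\Sing\cap{\cal K}$ is covered by countably many submanifolds of codimension larger than $\dim K+\dim V$. By Lemma \ref{thom}, for a residual set of $\gamma$ the map $\gamma\times{\rm id}_V$ is transversal to all these submanifolds over the interior of $K$. Then it avoids $\Sing$, and $0$ is a regular value of $\kappa\circ(\gamma\times{\rm id}_V)$. This is the required regularity. \qed

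\section{Applications}\label{appl}

In this section $G=SU(2)$ or $SO(3)$.

\subsection{The Morse--Smale property}

The Chern--Simons functional of $P$ is called {\it Morse--Bott} if, near every flat connection $\alpha$, the flat connections in the Coulomb slice form a manifold with tangent space $H^1_\alpha(Y,E)$. This includes the Morse case, in which all these spaces vanish. The condition does not involve the metric. Under it, every finite energy instanton on $Z$ converges exponentially with all derivatives, in a suitable gauge, to flat connections at both ends (\cite{MMR}; see \cite[Chapter 4]{D} for the Morse case).

Such an instanton is a {\it regular trajectory} if, for small $\delta>0$, every selfdual form in $L^2_{2,\delta}$ can be written as $d_A^+a$, where on each end $a$ is the sum of an element of $L^2_{3,\delta}$ and an infinitesimal flat deformation of the limit. This is the usual analytic expression of the transversality of stable and unstable manifolds.

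\begin{thry}\label{smale} Let $Y$ be a closed, connected, oriented 3-manifold and $P$ an $SU(2)$- or $SO(3)$-bundle over $Y$ whose Chern--Simons functional is Morse--Bott. For a residual set of smooth metrics $g$ on $Y$, every non-flat finite energy instanton on $(\R\times Y,dt^2+g)$ is a regular trajectory.
\end{thry}
\pf Fix an auxiliary metric. By the analytic implicit function theorem, the manifolds of flat connections in its Coulomb slices are analytic families. By separability we can choose countably many of them, $C_1,C_2,\dots$, such that every flat connection is carried into some $C_i$ by a gauge transformation homotopic to the identity. Apply Theorem \ref{generic} to all products $C=C_i\times C_j$ and all rational $\delta>0$, and intersect the resulting residual sets.

Let $g$ belong to the intersection, and let $A$ be a non-flat finite energy instanton. After a gauge transformation, $A$ converges exponentially to a pair $c\in C_i\times C_j$, for some $i$, $j$. For all sufficiently small $\delta$ one has $A-A_c\in L^2_{3,\delta}$, and $(g,c)$ is admissible. By Remark \ref{su2}, $A$ is full. So, for small rational $\delta$, it defines a point of ${\cal M}$, and this point is regular. \qed

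\begin{co} Let $Y$ be an integral homology sphere such that $H^1_\alpha(Y,E)=0$ for every flat $SU(2)$-connection $\alpha$. For a generic metric on $Y$, the Floer complex is defined with zero perturbation. Its generators are the irreducible flat connections, and its differential counts solutions of $F_A^+=0$ on the Riemannian product $\R\times Y$.
\end{co}
\pf The construction in \cite{F}, \cite[Chapter 5]{D} requires the non-degeneracy of the flat connections and the regularity of the trajectories, including those which have the trivial connection as a limit. The first condition is our hypothesis, and it implies the regularity of the constant trajectories. For the others use Theorem \ref{smale}. \qed

\noindent{\bf Example.} By \cite{FS}, the corollary applies to the Brieskorn homology spheres $\Sigma(a_1,a_2,a_3)$, and Theorem \ref{smale} applies to all Seifert fibred homology spheres.

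\subsection{Metrics without trajectories of low index}

The theorem for families also gives a connectedness statement, of the kind obtained in \cite{Te} for the metrics with regular reductions.

\begin{co} Let $\alpha_\pm$ be flat connections with $H^0_{\alpha_\pm}=H^1_{\alpha_\pm}=0$, and fix a homotopy class of paths between their gauge classes, of index $j\leq0$. Let $\Met_{\rm good}$ be the set of smooth metrics which admit no non-flat trajectory in this class. Then $\Met_{\rm good}$ is residual. For $1\leq k\leq-j$, every smooth map $S^{k-1}\to\Met_{\rm good}$ extends to a smooth map $D^k\to\Met_{\rm good}$. In particular $\Met_{\rm good}$ is path connected if $j<0$.
\end{co}
\pf Let $K$ be a point or the disc $D^k$. The space $\Gamma$ is non-empty, because $\Met$ is convex. Take $\gamma\in\Gamma$ satisfying the conclusion of Theorem \ref{generic} for all rational $\delta$, with $C$ a point. The non-flat trajectories over the interior of $K$ form a manifold of dimension $j+\dim K\leq0$. The translates of any such trajectory would give a non-constant path in this manifold. Hence it is empty. \qed

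\section{Appendix}

\subsection{Unique continuation of parallel sections}

The following lemma is a linear version of \cite[Lemma 4.3.21]{DK}. We use the same method, namely the radial gauge and the convexity argument of Agmon and Nirenberg.

\begin{lm}\label{uc} Consider a Euclidean vector bundle over $(Z,dt^2+g)$ with a smooth orthogonal connection whose curvature is anti-selfdual. Every germ of a parallel section extends to a parallel section over the universal cover of $Z$.
\end{lm}
\pf The injectivity radius of $Z$ is positive. It suffices to extend every germ at a point $z$ to every ball about $z$ of smaller radius, for then the sheaf of parallel sections is locally constant.

Trivialize the bundle by radial parallel transport, and extend the germ to a constant section $v$. The form $\psi=\nabla v$ has no radial component, so it is a path $\psi(r)$ of vector valued 1-forms on $S^3$. It vanishes for small $r$. The covariant exterior derivative of $\psi$ is the curvature applied to $v$, which is anti-selfdual. Hence
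$$\dot\psi=T_r\psi+f\ ,\qquad T_r=-*_rd\ ,\qquad\|f\|\leq{\rm const}\,\|\psi\|\ ,$$
where $*_r$ and the $L^2$-norms refer to the metric of the geodesic sphere of radius $r$. All constants are uniform on compact intervals of positive radii.

Suppose that $\psi(r_0)=0$ and $\psi\neq0$ on $(r_0,r_1]$, where $r_0>0$. Put $\nu=\langle T_r\psi,\psi\rangle/\|\psi\|^2$. The numerator equals $-\int\langle d\psi\wedge\psi\rangle$, which does not involve the metric, so its derivative is $2\langle T_r\psi,\dot\psi\rangle$. The derivative of the denominator is $2\langle\psi,\dot\psi\rangle+O(\|\psi\|^2)$. Therefore
$$\dot\nu=\frac{2\|T_r\psi-\nu\psi\|^2+2\langle T_r\psi-\nu\psi,f\rangle}{\|\psi\|^2}+O(|\nu|)\geq-{\rm const}\,(1+|\nu|)\ .$$
It follows that $\nu$ is bounded above on $(r_0,r_1]$. So is $\frac d{dr}\log\|\psi\|^2=2\nu+O(1)$. Thus $\|\psi\|$ is bounded away from zero on $(r_0,r_1]$, a contradiction. \qed

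\subsection{Analytic sets and transversality}

\begin{lm}\label{analytic} Let $X$ be the common zero set of a family of real analytic functions on a separable analytic Banach manifold. Suppose that $X$ contains no non-empty analytic submanifold of finite codimension. Then, for every $k$, it is covered by countably many connected analytic submanifolds of codimension $k$.
\end{lm}
\pf The case $k=0$ is clear. Let $\Sigma$ be a connected analytic submanifold of codimension $k$. Some function $\psi$ of the family does not vanish identically on $\Sigma$, so it has finite order at each of its zeros in $\Sigma$. Cover $\Sigma$ by countably many charts, and choose in each chart a countable dense set of constant vector fields. Every zero of $\psi$ lies in one of the sets
$$\{\partial_{v_1}\cdots\partial_{v_j}\psi=0\ ,\ \ \partial_{v_0}\partial_{v_1}\cdots\partial_{v_j}\psi\neq0\}\ ,\qquad j\geq0\ ,$$
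with $v_0,\dots,v_j$ among the chosen fields. These sets are analytic hypersurfaces of $\Sigma$, with countably many components in all. The lemma follows by induction. \qed

\begin{lm}\label{thom} Let $\Sigma$ be a smooth submanifold of finite codimension of a local model ${\cal U}\times V$, and let $\Gamma$ be as in section \ref{families}. For $\gamma$ in a residual subset of $\Gamma$, the map $\gamma\times{\rm id}_V$ is transversal to $\Sigma$ over the interior of $K$.
\end{lm}
\pf The smooth tensors are dense among those of class ${\cal C}^4$. Hence $\Sigma$ is a countable union of pieces $\Sigma'$ with the following properties: $\Sigma'$ is closed in $\Met^4\times\ker L$, its projection to $\ker L$ is bounded, and there are finitely many smooth tensors $m_i$ which, together with $\ker L$, span the normal space of $\Sigma$ at every point near $\Sigma'$.

Let $K'$ be a compact subset of the interior of $K$. Transversality over $K'$ at the points of $\Sigma'$ is an open condition on $\gamma$. It is also a dense one, by Sard's theorem applied to the finite dimensional family $\gamma+\chi\sum\xi_im_i$. Here $\xi$ is small, and $\chi$ is a function on $K$ which equals $1$ near $K'$ and vanishes near $\partial K$. It remains to intersect over all pieces $\Sigma'$ and over an exhausting sequence of sets $K'$. \qed

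\end{document}
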